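\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,latexsym,amsmath,amsthm}

\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Dfi}{Definition}[section]

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}

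\begin{document}
\title{A Viscosity Method in the Min-max Theory of\\ Monopoles and Sphalerons.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We study the Yang-Mills-Higgs energy on $\R^3$ for an arbitrary compact connected gauge group, an arbitrary representation, and a potential which vanishes along a non-degenerate orbit. We prove, without any symmetry assumption, that every min-max level is the sum of the energies of finitely many smooth solutions, whose total Morse index is at most the number of parameters. The energy is relaxed by a small confining term, and Struwe's monotonicity trick gives critical points satisfying an entropy condition. This condition yields a virial identity, which prevents energy from escaping into the unbroken gauge field. As a consequence, Manton's barrier in the Weinberg-Salam theory is realized by static solutions for every mixing angle and every Higgs mass. We also obtain stable monopoles whose charges generate the second homotopy group of the vacuum manifold, and a non-trivial neutral solution whenever a non-abelian group is broken to a torus.}

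\medskip

\noindent{\bf Math. Class. 58E15, 70S15, 81T13, 58E05, 35J50}

\section{Introduction}

When a gauge group $G$ is spontaneously broken to a subgroup $H$, a static field of finite energy on $\R^3$ defines at infinity a map from $S^2$ into the manifold of vacua $G/H$. Since the work of 't Hooft \cite{tH} and Polyakov \cite{Po}, the homotopy class of this map is known as the magnetic charge, and a non-trivial $\pi_2(G/H)$ is expected to produce solutions of the field equations. The classical existence proofs either impose spherical symmetry, which leads to ordinary differential equations \cite{TFS}, or suppress the Higgs potential and solve the first order equations of Bogomolny \cite{JT}, \cite{Ta1}.

The higher homotopy groups of $G/H$ should produce saddle points. The first rigorous result of this kind is due to Taubes \cite{Ta2}. For the adjoint representation of $SU(2)$ and a vanishing potential, he minimized the maximal energy along non-contractible loops and found a non-trivial solution of charge zero. He then developed a full min-max theory for this model \cite{Ta3}. Sibner and Talvacchia \cite{ST} extended the first of these results to positive Higgs coupling. More recently Cheng, Fadel and Lara \cite{CFL} constructed min-max solutions on closed 3-manifolds and described their bubbling. All these works concern the adjoint representation of $SU(2)$.

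In 1983 Manton \cite{Ma} found non-contractible loops in the Weinberg-Salam theory, where $G/H=S^3$. He proposed that the min-max level over these loops, which is the height of the barrier between neighbouring vacua, is the energy of a static solution. This solution was named the {\it sphaleron} in \cite{KM}, and Forg\'acs and Horv\'ath \cite{FH} formulated the same principle for general field theories. The argument is only heuristic, because $\R^3$ is not compact. For zero mixing angle a spherically symmetric solution exists, as Burzlaff proved \cite{Bu}. For the physical angle spherical symmetry is lost and the sphaleron has been computed numerically \cite{KKB}. Moreover a symmetric ansatz says little about the barrier: the computations of \cite{KB} and \cite{Ya} indicate that the symmetric solution lies strictly above it when the Higgs mass is large. To our knowledge it has not been proved, for any value of the parameters, that the barrier is realized by solutions.

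\medskip

The purpose of this work is to give such a proof, in a form which applies to every gauge group. Let $G$ be a compact connected Lie group. Its Lie algebra $\g$ carries an invariant scalar product, which contains the gauge couplings. Let $G$ act orthogonally on a euclidean space $V$, and let $W:V\to[0,\infty)$ be smooth and invariant. We assume throughout:
\begin{itemize}
\item[(H1)] $\cN:=W^{-1}(0)$ is a single orbit $G\cdot v\simeq G/H$;
\item[(H2)] for $y\in\cN$, the kernel of $\nabla^2W(y)$ is $T_y\cN$;
\item[(H3)] $W(y)\ge c\,|y|^2$ for large $|y|$, and $|\nabla^3W(y)|\le C(1+|y|)$.
\end{itemize}
A {\it pair} $u=(A,\phi)$ consists of a $\g$-valued 1-form and a $V$-valued map on $\R^3$. Pairs are smooth unless otherwise stated. We write $D_i\phi=\p_i\phi+A_i\phi$ and $F_{ij}=\p_iA_j-\p_jA_i+[A_i,A_j]$, we set $|F|^2=\sum_{i<j}|F_{ij}|^2$, and we sum over repeated indices. The energy is
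\[
Y(u):=\int_{\R^3}e(u)\,dx\ ,\qquad e(u):=\tfrac12|F|^2+\tfrac12|D\phi|^2+W(\phi)\ .
\]
It is invariant under the gauge transformations $g\cdot u=(\Ad_gA-dg\,g^{-1},g\phi)$. Define $J(y,z)\in\g$ by $\langle J(y,z),X\rangle=\langle Xy,z\rangle$ for all $X\in\g$. A {\it solution} is a pair of finite energy satisfying the Euler-Lagrange equations
\be
\label{YMH}
D_iF_{ij}=J(\phi,D_j\phi)\ ,\qquad D_iD_i\phi=\nabla W(\phi)\ .
\ee
It is {\it non-trivial} if $Y(u)>0$. A pair with $Y(u)=0$ is called a {\it vacuum}.

We follow the viscosity method introduced by Rivi\`ere \cite{Ri} for minimal surfaces. One adds to the Lagrangian a small term which restores compactness, selects critical points for which this term is negligible, and passes to the limit. Here compactness fails at spatial infinity, and the relaxed energy is
\[
Y^\sigma(u):=Y(u)+\sigma\,\Om(u)\ ,\qquad \Om(u):=\int_{\R^3}\om\ e(u)\,dx\ .
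\]
The {\it weight} $\om$ is a smooth function such that
\be
\label{weight}
\om\ge1\ ,\qquad \lim_{|x|\to\infty}\om(x)=+\infty\ ,\qquad (1+|x|)^j\,|\nabla^j\om|\le C_j\quad\mbox{for } j\ge1\ .
\ee
A {\it critical point} of $Y^\sigma$ is a pair with $Y^\sigma(u)<\infty$ which is critical for compactly supported variations. Its index $\ind(u)$ is the supremum of the dimensions of the spaces of such variations on which $d^2Y^\sigma(u)$ is negative definite. A solution of index $0$ is called {\it stable}.

\begin{Dfi}
\label{df-charge}
Let $U_{x,y}$ be the parallel transport from $y$ to $x$ along the segment, and set
\[
\ov\phi(x):=\frac1{|B_1|}\int_{B_1(x)}U_{x,y}\,\phi(y)\,dy\ .
\]
If $Y(u)<\infty$, then for large $|x|$ the point $\ov\phi(x)$ lies in a tubular neighbourhood of $\cN$, with nearest point projection $\Pi$ (lemma~\ref{lm-mean}). The {\bf charge} of $u$ is the free homotopy class of $\Pi\circ\ov\phi$ on large spheres, and $u$ is {\bf neutral} if this class is trivial. We say that $q_1,\dots,q_N$ {\bf add up to} $q$ if they have representatives in $\pi_2(\cN)$ whose sum represents $q$.\hfill$\Box$
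\end{Dfi}

The first main result describes the limit $\sigma\to0$.

\begin{Th}
\label{th-main}
Let $\sigma_k\ge0$ tend to $0$. Let $u_k$ be critical points of $Y^{\sigma_k}$ with $Y(u_k)\to\beta\in(0,\infty)$, which satisfy the entropy condition
\be
\label{entropy}
Y^{\sigma_k}(u_k)-Y(u_k)\longrightarrow0\ .
\ee
Then, along a subsequence, there exist $N\ge1$ non-trivial solutions $u^1,\dots,u^N$ of (\ref{YMH}) and points $x_k^1,\dots,x_k^N$, whose mutual distances tend to infinity, such that $u_k(x_k^i+\cdot)$ converges to $u^i$ in $C^\infty_{loc}$ modulo gauge. Moreover
\[
\beta=\sum_{i=1}^NY(u^i)\ ,\qquad\sum_{i=1}^N\ind(u^i)\le\liminf_{k\to\infty}\ind(u_k)\ ,
\]
and for large $k$ the charges of the $u^i$ add up to the charge of $u_k$.\hfill$\Box$
\end{Th}

The main difficulty comes from the unbroken group $H$, which may be non-abelian. If $\phi$ is parallel and takes its values in $\cN$, then $A$ is an arbitrary $H$-connection and $Y$ is its Yang-Mills energy. Dilating by a factor $L$ divides this energy by $L$. A fixed amount of energy can therefore be spread over a large region with arbitrarily small density, where no local estimate detects it. We exclude this in two steps. First, the entropy condition implies that Derrick's virial identity holds in the limit (lemma~\ref{lm-virial}). This identity expresses the whole energy in terms of $|D\phi|^2$ and $W(\phi)$. Second, these two quantities decay exponentially away from a bounded number of unit balls, whatever the $H$-connection does there (lemma~\ref{lm-decay}).

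We now describe the min-max problems to which theorem~\ref{th-main} applies. Let $P$ be a connected finite simplicial complex of dimension $d\ge0$. A {\it family} over $P$ is a map $p\mapsto u_p$, continuous for the $C^\infty_{loc}$ topology, such that
\[
\lim_{L\to\infty}\ \sup_{p\in P}\int_{|x|>L}e(u_p)=0\ .
\]
Its {\it type} is the homotopy class, for large $L$, of the map $(p,x)\mapsto\Pi(\ov\phi_p(Lx))$ from $P\times S^2$ into $\cN$. The family is {\it essential} if this map does not extend continuously to $P\times\ov{B^3}$. All the members of a family have the same charge.

\begin{Dfi}
\label{df-adm}
A non-empty set $\cA$ of essential families over $P$, all of the same type, is {\bf admissible} if it is stable under the perturbations $u_p\mapsto u_p+\xi_p$, where $p\mapsto\xi_p$ is continuous in $C^\infty$, the $\xi_p$ are supported in a fixed ball, and $\xi_p=0$ whenever $u_p$ is a vacuum. Its {\bf width} is
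\[
\beta(\cA):=\inf_{(u_p)\in\cA}\ \max_{p\in P}\,Y(u_p)\ .
\]
\hfill$\Box$
\end{Dfi}

\noindent{\bf Example.} The set of all families of a given essential type is admissible. So is the subset of those which are vacua at prescribed parameters, if it is not empty. The Weinberg-Salam theory corresponds to $G=SU(2)\times U(1)$, $V=\C^2$ and $W(y)=\lambda(|y|^2-1)^2$ with $\lambda>0$. Manton's loops are the families over $S^1$ which start at a vacuum and whose type $S^1\times S^2\to S^3$ has degree one. We denote their width by $\beta_{EW}$.\hfill$\Box$

\medskip

The second main result is the realization of every width.

\begin{Th}
\label{th-minmax}
Let $\cA$ be an admissible set of families over a complex of dimension $d$. Then $\beta(\cA)>0$, and there exist non-trivial solutions $u^1,\dots,u^N$ of (\ref{YMH}) such that
\[
\beta(\cA)=\sum_{i=1}^NY(u^i)\qquad\mbox{and}\qquad\sum_{i=1}^N\ind(u^i)\le d\ .
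\]
Their charges add up to the charge of the families of $\cA$.\hfill$\Box$
\end{Th}

\begin{Co}
\label{co-exist}
If $\pi_k(\cN)\neq0$ for some $k\ge2$, there is a non-trivial solution of index at most $k-2$. In particular a non-trivial solution exists whenever $\cN$ is not a torus or a point. Moreover $\pi_2(\cN)$ is generated by the representatives of the charges of the stable solutions.\hfill$\Box$
\end{Co}

\begin{Co}
\label{co-ew}
For all values of the two gauge couplings and of $\lambda>0$, the barrier $\beta_{EW}$ is the sum of the energies of finitely many non-trivial solutions of the Weinberg-Salam equations, of total index at most $1$. In particular, either $\beta_{EW}$ is the energy of one solution of index exactly $1$, or there is a stable non-trivial solution of energy at most $\beta_{EW}$.\hfill$\Box$
\end{Co}

\noindent{\bf Open problem}: No stable electroweak soliton is expected to exist, but we do not exclude the second alternative in corollary~\ref{co-ew}. Doing so would show that the barrier is realized by a single solution.

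\medskip

In a theory with monopoles, the solutions given by theorem~\ref{th-minmax} could all be monopoles. When $H$ is abelian we can rule this out by an energy estimate.

\begin{Th}
\label{th-neutral}
Assume that $G$ is not abelian and that $H$ is a torus, possibly trivial. Then there exists a non-trivial neutral solution of index at most $1$.\hfill$\Box$
\end{Th}

For the adjoint representation of $SU(2)$, theorem~\ref{th-neutral} gives the solution of Sibner and Talvacchia \cite{ST} together with an index bound. It also covers the breaking of any compact non-abelian group to a maximal torus. Theorem~\ref{th-minmax} has no restriction on $H$, and applies for instance to the electroweak theory with the colour group added.

Besides the scheme of \cite{Ri}, the proofs use several earlier ideas. The selection of critical points is Struwe's monotonicity trick \cite{St}. The use of a scaling identity to control min-max sequences goes back to Jeanjean \cite{Je}. Lemma~\ref{lm-deform} is a gauge invariant variant of the second order min-max principle of Fang and Ghoussoub \cite{FG}. Lemma~\ref{lm-decay} follows the treatment of the Higgs mechanism by Jaffe and Taubes \cite{JT}. The loop of section~\ref{sec-neutral} is modelled on the monopole-antimonopole loop of Taubes \cite{Ta2}, with a reflection argument in place of the computation of the interaction energy. Uhlenbeck's theorems are recalled in the appendix.

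\section{The viscous relaxation of the Yang-Mills-Higgs energy.}

We fix $\delta_0>0$ such that $\Pi$ is smooth on $\{\dist(\cdot,\cN)<\delta_0\}$. We also fix a smooth non-decreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. By (H1)--(H3),
\be
\label{pot}
\dist(y,\cN)^2\le C\,W(y)\ \mbox{ on }V\ ,\qquad W\le C\,|\nabla W|^2\ \mbox{ near }\cN\ .
\ee
Kato's inequality $|\nabla|\phi||\le|D\phi|$ and (H3) show that the $L^6$ norm of $\phi$ on a ball is bounded in terms of the radius and of $Y(u)$.

\subsection{The topology at infinity of pairs of finite energy.}

\begin{Lm}
\label{lm-mean}{\bf[Covariant Mean]}
There exists $\eta_0>0$ such that $\int_{B_1(x)}e(u)\le\eta_0$ implies $\dist(\ov\phi(x),\cN)<\delta_0$. Moreover any two pairs satisfy, with norms taken on $B_1(x)$,
\be
\label{mean-cont}
|\ov\phi(x)-\ov{\phi'}(x)|\le C\,\|\phi-\phi'\|_{L^2}+C\,\|\phi\|_{L^2}\,\|A-A'\|_{L^4}^{1/2}\ .
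\ee
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-mean}.} Take $x=0$ and let $\eta:=\int_{B_1}e(u)\le1$. The mean $\ov\phi$ is gauge covariant, so for the first statement we may use the radial gauge $x_iA_i=0$. In this gauge $\ov\phi(0)$ is the usual average of $\phi$ on $B_1$, and
\be
\label{radial}
A_j(x)=\int_0^1t\,x_i\,F_{ij}(tx)\,dt\ .
\ee
Minkowski's inequality gives $\|A\|_{L^2}\le C\int_0^1t^{-1/2}dt\ \|F\|_{L^2}\le C\sqrt\eta$. Hence
\[
\|\nabla\phi\|_{L^1}\le C\,\|D\phi\|_{L^2}+C\,\|A\|_{L^2}\|\phi\|_{L^2}\le C\sqrt\eta\ .
\]
Poincar\'e's inequality and (\ref{pot}) then give $\dist(\ov\phi(0),\cN)\le C\sqrt\eta$.

For the second statement, the two parallel transports are orthogonal maps of $V$, so $|U_{0,y}-U'_{0,y}|\le C\min\{1,\int_{[0,y]}|A-A'|\}$. Integrating in polar coordinates,
\[
\int_{B_1}|U_{0,y}-U'_{0,y}|^2\,dy\le C\int_{B_1}\frac{|A-A'|(z)}{|z|^2}\,dz\le C\,\|A-A'\|_{L^4}\ .
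\]
The Cauchy-Schwarz inequality yields (\ref{mean-cont}).\hfill$\Box$

\medskip

Charges and types are therefore well defined. The charge is gauge invariant, since every map from $\R^3$ into $G$ is homotopic to the constant $1$. If a family satisfies $\max_pY(u_p)\le\eta_0$, then $\Pi\circ\ov\phi_p$ is defined on all of $P\times\R^3$ and the family is not essential. Thus
\be
\label{positive}
\beta(\cA)\ge\eta_0\qquad\mbox{for every admissible }\cA\ .
\ee

Since $\cN$ is an orbit, for $y\in\cN$ and $z\in T_y\cN$ there is a unique $\alpha(y,z)\in\g$, orthogonal to the stabilizer of $y$, such that $\alpha(y,z)\,y=-z$. The map $\alpha$ is smooth, equivariant, and linear in $z$.

\begin{Lm}
\label{lm-families}{\bf[Existence of Essential Families]}
Let $P$ be a closed connected manifold. Every smooth map $\Psi:P\times S^2\to\cN$ is the type of a family, which can be taken to be a vacuum at each $p$ where $\Psi(p,\cdot)$ is constant. If $\pi_k(\cN)\ne0$ with $k\ge3$, there is an essential family over $S^{k-2}$.\hfill$\Box$
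\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-families}.} Fix $x_0\in S^2$, write $\psi_p(x)=\Psi(p,x/|x|)$, and set
\[
A_p:=\chi(|x|)\,\alpha(\psi_p,d\psi_p)\ ,\qquad\phi_p:=\chi(|x|)\,\psi_p+(1-\chi(|x|))\,\Psi(p,x_0)\ .
\]
For $|x|\ge2$ we have $\phi_p\in\cN$, $D\phi_p=0$ and $|F|\le C|x|^{-2}$. This is the required family.

Let now $\Psi$ be the composition of the collapsing map $S^{k-2}\times S^2\to S^k$ with a non-trivial element of $\pi_k(\cN)$. It defines a non-trivial element of $\pi_{k-2}$ of the space of based maps from $S^2$ to $\cN$. The evaluation at $x_0$ is a fibration with a section, so this element remains non-trivial in the space of free maps. If $\Psi$ extended to $P\times\ov{B^3}$, contracting the ball to $x_0$ would deform $\Psi$ into the constant map $\Psi(\cdot,x_0)$, a contradiction.\hfill$\Box$

\subsection{The choice of the weight.}

In the rest of this section $\cA$ is admissible and $\beta:=\beta(\cA)$. Choose families $(u^n_p)\in\cA$ with $\max_pY(u_p^n)\to\beta$, and let $\tau_n(L):=\sup_p\int_{|x|>L}e(u_p^n)$. Choose $L_1\ge1$ and $L_{i+1}\ge2L_i$ such that $\tau_n(L_i)\le2^{-i}$ for $n\le i$. The function
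\[
\om(x):=1+\sum_{i\ge1}\chi(|x|/L_i)
\]
satisfies (\ref{weight}). Let $\cA_\om$ be the set of the families of $\cA$ for which $\sup_p\int_{|x|>L}\om\,e(u_p)\to0$ as $L\to\infty$. It contains each $(u_p^n)$, because
\[
\int_{|x|>L}\om\,e(u^n_p)\le\tau_n(L)+\sum_{i\ge1}\tau_n(\max\{L,L_i\})\ ,
\]
and it is stable under the perturbations of definition~\ref{df-adm}. The function
\[
\beta(\sigma):=\inf_{(u_p)\in\cA_\om}\ \max_{p\in P}\,Y^\sigma(u_p)
\]
is finite, non-decreasing and at least $\beta$. Testing with $(u_p^n)$ shows that $\beta(\sigma)\to\beta$ as $\sigma\to0$.

\subsection{A gauge invariant deformation lemma.}

Let $\cH_L$ be the space of variations $\xi=(a,\psi)$ of class $W^{1,2}_0(B_L)$. At a pair $u$ we equip it with the gauge invariant Hilbert norm
\[
\|\xi\|_u^2:=\int|Da|^2+|a|^2+|D\psi|^2+|\psi|^2\ ,
\]
where $Da=(D_ia_j)_{i,j}$. Kato's and Sobolev's inequalities give $\|\xi\|_{L^6}\le C\|\xi\|_u$, with $C$ independent of $u$. Under the variation $\xi$, the fields $F_{ij}$ and $D_i\phi$ change respectively by
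\[
(D_ia_j-D_ja_i)+[a_i,a_j]\qquad\mbox{and}\qquad(D_i\psi+a_i\phi)+a_i\psi\ .
\]
If $Y(u)\le\La$, the linear terms are bounded in $L^2$ by $C\|\xi\|_u$ and the quadratic terms by $C\|\xi\|_u^2$. Together with (H3), this gives a constant $C_0\ge1$, depending on $\La$, $L$ and $\sigma$ but not on $u$, which bounds the norms of $dY^\sigma(u)$ and $d^2Y^\sigma(u)$ and satisfies
\be
\label{taylor}
\Big|Y^\sigma(u+\xi)-Y^\sigma(u)-dY^\sigma(u)\,\xi-\tfrac12\,d^2Y^\sigma(u)(\xi,\xi)\Big|\le C_0\|\xi\|_u^3\qquad\mbox{for }\|\xi\|_u\le1\ .
\ee

\begin{Lm}
\label{lm-deform}{\bf[Almost Critical Points]}
Let $\sigma,L>0$ and $\theta\in(0,1]$. For every small enough $\delta>0$, each family of $\cA_\om$ with $\max_pY^\sigma(u_p)\le\beta(\sigma)+\delta$ contains a pair $u$ such that
\begin{itemize}
\item[(i)] $Y^\sigma(u)\ge\beta(\sigma)-\delta$;
\item[(ii)] $|dY^\sigma(u)\,\xi|\le\theta\,\|\xi\|_u$ for all $\xi\in\cH_L$;
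\item[(iii)] $\cH_L$ has no subspace of dimension $d+1$ on which $d^2Y^\sigma(u)(\xi,\xi)\le-\theta\,\|\xi\|_u^2$.\hfill$\Box$
\end{itemize}
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-deform}.} Take $C_0$ for $\La=\beta(\sigma)+1$, and set
\[
\rho:=\frac{\theta}{32\,C_0^2}\ ,\qquad\tau:=\frac{\theta}{64\,C_0}\ ,\qquad c_1:=\min\Big\{\frac{\rho\,\theta^2}2,\frac{\theta\,\tau^2}8\Big\}\ .
\]
Let $\delta<c_1/2$, and suppose that no member of the family satisfies (i)--(iii). At the parameter $p$, norms and scalar products are those of $u_p$. Let $g_p\in\cH_L$ and $T_p$ be the vector and the self-adjoint operator which represent $dY^\sigma(u_p)$ and $d^2Y^\sigma(u_p)$. They depend continuously on $p$ in norm.

Let $f:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,-\theta]$ and to $0$ on $[-\theta/2,\infty)$. The operator $S_p:=f(T_p)$ is non-negative and continuous in $p$, and it has rank at least $d+1$ wherever (iii) fails. The open set $O:=\{p:\operatorname{rank}S_p\ge d+1\}$ therefore contains the compact set $K$ where (i) and (ii) hold. Let $\zeta:P\to[0,1]$ be continuous, equal to $1$ on $K$, with compact support $K'\subset O$.

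We claim that there are continuous maps $\eta:P\to\cH_L$, arbitrarily small in the uniform norm, such that
\[
v_p:=S_p(\eta_p-g_p)\ne0\qquad\mbox{for all }p\in K'\ .
\]
Indeed, $K'$ is covered by finitely many compact sets $K_i$, with bounded linear maps $I_i:\R^{d+1}\to\cH_L$ and $R_i:\cH_L\to\R^{d+1}$ such that $R_iS_pI_i$ is invertible for $p\in K_i$. Since $P$ has dimension $d$, the map $p\mapsto(R_iS_pI_i)^{-1}R_iv_p$ from $K_i$ into $\R^{d+1}$ becomes nowhere zero after the addition of an arbitrarily small continuous map $z:P\to\R^{d+1}$. Replacing $\eta$ by $\eta+I_iz$ makes $v_p$ non-zero on $K_i$. This condition is open, so we can start from $\eta=0$ and treat the $K_i$ one after the other.

Set $n_p:=v_p/\|v_p\|$. This vector lies in the range of $S_p$, hence $\langle T_pn_p,n_p\rangle\le-\theta/2$. Since $S_p\ge0$,
\[
\langle v_p,g_p\rangle=\langle v_p,\eta_p\rangle-\langle S_p(\eta_p-g_p),\eta_p-g_p\rangle\le\|v_p\|\,\|\eta_p\|\ ,
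\]
that is $\langle n_p,g_p\rangle\le\|\eta_p\|$. Let $t:=\tau\,\zeta(p)$, $\gamma:=\|g_p\|\le C_0$ and $\xi_p:=t\,n_p-\rho\,g_p$. By (\ref{taylor}),
\[
Y^\sigma(u_p+\xi_p)-Y^\sigma(u_p)\le t\|\eta_p\|-\rho\gamma^2-\frac\theta4t^2+C_0\rho\,t\gamma+\frac{C_0}2\rho^2\gamma^2+4C_0(t^3+\rho^3\gamma^3)\ .
\]
Using $C_0\rho\,t\gamma\le\rho\gamma^2/4+C_0^2\rho\,t^2$ and the values of $\rho$ and $\tau$, we obtain
\[
Y^\sigma(u_p+\xi_p)-Y^\sigma(u_p)\le\tau\|\eta_p\|-\frac\rho2\gamma^2-\frac\theta8t^2\ .
\]
Where (i) holds, either $\gamma>\theta$ or $t=\tau$, so the right-hand side is at most $\tau\|\eta_p\|-c_1$. Elsewhere $Y^\sigma(u_p)<\beta(\sigma)-\delta$. For $\eta$ small enough we thus have $\max_pY^\sigma(u_p+\xi_p)<\beta(\sigma)$.

This inequality persists if $\xi_p$ is replaced by its projection, for a fixed scalar product, onto a suitable finite dimensional subspace of $C_c^\infty(B_L)$. If $u_p$ is a vacuum, then $g_p=0$ and $S_p=0$, so $\xi_p=0$. The perturbed family belongs to $\cA_\om$, which contradicts the definition of $\beta(\sigma)$.\hfill$\Box$

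\subsection{Struwe's monotonicity trick.}

\begin{Prop}
\label{pr-struwe}
There exist $\sigma_k>0$ tending to $0$ and critical points $u_k$ of $Y^{\sigma_k}$, with the charge of the families of $\cA$, such that
\[
Y(u_k)\to\beta\ ,\qquad\ind(u_k)\le d\ ,\qquad\sigma_k\,\Om(u_k)=o\Big(\frac1{\log\sigma_k^{-1}}\Big)\ .
\]
\hfill$\Box$
\end{Prop}

\noindent{\bf Proof of proposition~\ref{pr-struwe}.} The monotone function $\beta(\sigma)$ is differentiable almost everywhere, and $\beta'$ is integrable near $0$, whereas $1/(\sigma\log\sigma^{-1})$ is not. Hence there are points of differentiability $\sigma_k\to0$ with $\sigma_k\log\sigma_k^{-1}\,\beta'(\sigma_k)\to0$. Fix one of them, call it $\sigma\in(0,1)$, and let $\kappa:=2\beta'(\sigma)+4$. It suffices to find a critical point $u$ of $Y^\sigma$, with the right charge, such that
\be
\label{goal}
\ind(u)\le d\ ,\qquad\Om(u)\le\kappa\ ,\qquad\beta(\sigma)-\sigma\kappa\le Y(u)\le\beta(\sigma)\ .
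\ee

\noindent{\bf Step 1 : An almost critical sequence.} For small $s>0$ there is a family of $\cA_\om$ with $\max_pY^{\sigma+s}(u_p)\le\beta(\sigma)+\delta$, where $\delta:=\kappa s/2$. Given an integer $j\ge1$, take $s$ so small that $\delta\le1/j$ and that lemma~\ref{lm-deform} applies with $L=j$ and $\theta=1/j$. We obtain a pair $u_j=(A_j,\phi_j)$ satisfying (i)--(iii). In particular
\be
\label{Om-bound}
Y^\sigma(u_j)\to\beta(\sigma)\ ,\qquad\Om(u_j)=\frac{Y^{\sigma+s}(u_j)-Y^\sigma(u_j)}{s}\le\frac{2\delta}s=\kappa\ .
\ee
In this proof $j$ labels the sequence. Since $\om\to\infty$, (\ref{Om-bound}) implies
\be
\label{tight}
\lim_{L\to\infty}\ \sup_j\int_{|x|>L}e(u_j)=0\ .
\ee

\noindent{\bf Step 2 : The weak limit.} By theorem~\ref{th-uhl}, after gauge transformations and along a subsequence, $A_j$ converges weakly in $W^{1,2}_{loc}$. These gauge transformations are of class $W^{2,2}_{loc}$, hence continuous. We may replace them by smooth approximations, changing $u_j$ by $o(1)$ in $W^{1,2}(B_j)$. Properties (i)--(iii) are gauge invariant.

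As $\phi_j$ is bounded in $L^6_{loc}$, it is also bounded in $W^{1,2}_{loc}$. So we may assume that $u_j\to u=(A,\phi)$ weakly in $W^{1,2}_{loc}$ and strongly in $L^4_{loc}$. Then $F_{A_j}$ and $D_{A_j}\phi_j$ converge weakly in $L^2$ to $F_A$ and $D_A\phi$, while $W(\phi_j)$, $\nabla W(\phi_j)$ and $\nabla^2W(\phi_j)$ converge in $L^1_{loc}$. By (ii), $u$ is a weak critical point of $Y^\sigma$. By lemma~\ref{lm-reg} it is smooth in a suitable gauge. Composing with this gauge and approximating once more, we may assume that $u$ and all the $u_j$ are smooth.

\medskip

\noindent{\bf Step 3 : The energy.} Let $\zeta\ge0$ be smooth with compact support. The variation $\xi_j:=\zeta\,(u_j-u)$ has bounded norm $\|\xi_j\|_{u_j}$ and tends to $0$ in $L^4$. The first variations of $F$ and $D\phi$ at $u_j$ in the direction $\xi_j$ are therefore equal to $\zeta(F_{A_j}-F_A)$ and $\zeta(D_{A_j}\phi_j-D_A\phi)$, up to terms tending to $0$ in $L^2$. Moreover $\nabla W(\phi_j)$ is bounded in $L^2_{loc}$. Hence (ii) gives
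\[
\int\zeta\,(1+\sigma\om)\Big[\langle F_{A_j},F_{A_j}-F_A\rangle+\langle D_{A_j}\phi_j,D_{A_j}\phi_j-D_A\phi\rangle\Big]\longrightarrow0\ .
\]
It follows that $e(u_j)\to e(u)$ in $L^1_{loc}$, and by (\ref{tight}) that $Y(u_j)\to Y(u)$. With (\ref{Om-bound}) and Fatou's lemma, this proves the last two assertions of (\ref{goal}).

\medskip

\noindent{\bf Step 4 : The index and the charge.} For a fixed smooth compactly supported $\xi$, both $d^2Y^\sigma(u_j)(\xi,\xi)$ and $\|\xi\|_{u_j}$ converge to their values at $u$. So (iii) implies $\ind(u)\le d$. By (\ref{tight}) and lemma~\ref{lm-mean}, there is a radius $L$ such that the charges of $u$ and of all the $u_j$ can be computed on $\p B_L$. By (\ref{mean-cont}), $\ov{\phi_j}\to\ov\phi$ uniformly on this sphere. Hence $u$ has the charge of the $u_j$.\hfill$\Box$

\subsection{The almost conservation law satisfied by the critical points of $Y^\sigma$.}

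Write $w:=1+\sigma\om$ and $b:=\nabla\log w$. For $\sigma\le1$, (\ref{weight}) gives $|\nabla^jb|\le C_j\,\sigma$ for all $j\ge0$. The critical points of $Y^\sigma$ satisfy
\be
\label{EL}
D_iF_{ij}+b_iF_{ij}=J(\phi,D_j\phi)\ ,\qquad D_iD_i\phi+b_iD_i\phi=\nabla W(\phi)\ .
\ee

\begin{Lm}
\label{lm-virial}{\bf[Virial Identity]}
Every critical point of $Y^\sigma$, $\sigma\ge0$, satisfies
\[
\Big|Y(u)-\int_{\R^3}\big(|D\phi|^2+4\,W(\phi)\big)\Big|\le C\,\big(Y^\sigma(u)-Y(u)\big)\ .
\]
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-virial}.} Let $T_{ij}:=e\,\delta_{ij}-\langle F_{ik},F_{jk}\rangle-\langle D_i\phi,D_j\phi\rangle$. From (\ref{EL}), the Bianchi identity and $[D_i,D_j]\phi=F_{ij}\phi$ we get
\[
\begin{array}{l}
\displaystyle\p_i\big(w\langle F_{ik},F_{jk}\rangle\big)=w\,\langle F_{jk}\phi,D_k\phi\rangle+\tfrac12\,w\,\p_j|F|^2\ ,\\[2mm]
\displaystyle\p_i\big(w\langle D_i\phi,D_j\phi\rangle\big)=w\,\p_j\big(W(\phi)\big)+\tfrac12\,w\,\p_j|D\phi|^2+w\,\langle F_{ij}\phi,D_i\phi\rangle\ .
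\end{array}
\]
The sum of the right-hand sides is $w\,\p_je$, so $\p_i(w\,T_{ij})=e\,\p_jw$. We test this identity with $(1-\chi(|x|/L))\,x_j$ and let $L\to\infty$. Since $|T|\le Ce$ and $we\in L^1$, we obtain
\[
\int w\ \operatorname{tr}T=-\int e\ x\cdot\nabla w\ .
\]
Now $|x\cdot\nabla w|\le C\sigma\le C(w-1)$, so that $|\int\operatorname{tr}T|\le C\int(w-1)\,e$. Finally $\operatorname{tr}T=|D\phi|^2+4W(\phi)-e$.\hfill$\Box$

\subsection{Proof of theorem~\ref{th-minmax} and of its corollaries.}

Theorem~\ref{th-minmax} follows from (\ref{positive}), proposition~\ref{pr-struwe} and theorem~\ref{th-main}, which is proved in the next section.

For corollary~\ref{co-exist} we use the families of lemma~\ref{lm-families}. If $k\ge3$ we take $P=S^{k-2}$. For a non-zero $q\in\pi_2(\cN)$ we take $P$ to be a point and $\cA$ to be the set of all pairs of charge $q$. Then $d=0$, and we obtain stable solutions whose charges add up to $q$. Finally, a compact connected Lie group acting effectively on a closed aspherical manifold is a torus \cite{CR}. So if $\pi_k(\cN)=0$ for all $k\ge2$, then $\cN$ is an orbit of a torus, hence a torus or a point.

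For corollary~\ref{co-ew}, a map of degree one from $S^1\times S^2$ to $S^3$ does not extend to $S^1\times\ov{B^3}$, and it can be chosen constant on one sphere $\{p\}\times S^2$. By lemma~\ref{lm-families}, Manton's loops form an admissible set with $d=1$. If none of the resulting solutions is stable, the index bound forces $N=1$ and $\ind(u^1)=1$.\hfill$\Box$

\section{The passage to the limit $\sigma\to0$.}

The goal of this section is to prove theorem~\ref{th-main}. For a pair $u$ and $\delta>0$ we introduce the {\it core}
\[
Z(u):=\big\{x\in\R^3\ ;\ \dist(\phi(x),\cN)\ge\delta\ \mbox{ or }\ |F(x)|\ge\delta\big\}\ .
\]
The value of $\delta$ is fixed by the following lemma.

\begin{Lm}
\label{lm-decay}{\bf[Decay of the Massive Fields]}
There exist $\delta\in(0,\delta_0/2)$, $\sigma_0\in(0,1]$ and $c>0$ such that every critical point of $Y^\sigma$ with $0\le\sigma\le\sigma_0$ and $Y(u)\le\La$ satisfies
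\[
|D\phi|^2(x)+W(\phi(x))\le C(\La)\ \exp\big(-c\,\dist(x,Z(u))\big)\ .
\]
If $Z(u)$ is empty, the left-hand side vanishes identically.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-decay}.} Commuting derivatives gives
\[
D_iD_iD_j\phi=D_jD_iD_i\phi+2\,F_{ij}D_i\phi+(D_iF_{ij})\,\phi\ .
\]
We insert (\ref{EL}) and use $D_jD_i\phi+F_{ij}\phi=D_iD_j\phi$, to find
\[
(D_iD_i+b_iD_i)D_j\phi=\nabla^2W(\phi)\,D_j\phi+J(\phi,D_j\phi)\,\phi+2\,F_{ij}D_i\phi-\p_jb_i\,D_i\phi\ .
\]
Let $\cL:=\Delta+b\cdot\nabla$ and $Q_y(z):=\nabla^2W(y)(z,z)+|J(y,z)|^2$. Taking the scalar product with $D_j\phi$,
\[
\tfrac12\,\cL|D\phi|^2\ge\sum_jQ_\phi(D_j\phi)-C\,(|F|+\sigma)\,|D\phi|^2\ .
\]
For $y\in\cN$ both terms of $Q_y(z)$ are non-negative. By (H2) the first vanishes only if $z\in T_y\cN$. The second vanishes only if $z$ is orthogonal to $\g\,y$, which equals $T_y\cN$ by (H1). Hence $Q_y$ is uniformly positive definite for $y$ near $\cN$. For $\delta$ and $\sigma_0$ small we obtain $\cL|D\phi|^2\ge c_0|D\phi|^2$ outside $Z(u)$, with $c_0>0$. By (\ref{EL}) and (\ref{pot}) we also have, outside $Z(u)$,
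\[
\cL\,W(\phi)=|\nabla W(\phi)|^2+\nabla^2W(\phi)(D_i\phi,D_i\phi)\ge C^{-1}W(\phi)-C\,|D\phi|^2\ .
\]
So for a large constant $K$, the function $m:=W(\phi)+K|D\phi|^2$ satisfies $\cL m\ge\kappa\,m$ outside $Z(u)$, for some $\kappa>0$. By lemma~\ref{lm-reg}, $m\le C(\La)$ on $\R^3$.

We may assume $|b|\le1$. Choose $\gamma>0$ with $\gamma^2+\gamma\le\kappa$, and suppose that the open ball $B_r(y)$ does not meet $Z(u)$. The function $z(x):=\sum_i\cosh(\gamma(x_i-y_i))$ satisfies $\cL z\le\kappa z$, and $z\ge\cosh(\gamma r/\sqrt3)$ on $\p B_r(y)$. The maximum principle gives $m(y)\le3\,C(\La)/\cosh(\gamma r/\sqrt3)$, which proves both assertions.\hfill$\Box$

\begin{Lm}
\label{lm-quanti}{\bf[Energy Quantization]}
For each $\La$ there is $\eta_1>0$ such that, under the assumptions of lemma~\ref{lm-decay},
\[
\int_{B_1(x)}e(u)\ge\eta_1\qquad\mbox{for all }x\in Z(u)\ .
\]
Consequently $Z(u)$ is covered by at most $\La/\eta_1$ balls of radius $2$ centered on $Z(u)$.\hfill$\Box$
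\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-quanti}.} By lemma~\ref{lm-reg}, the gauge invariant functions $|F|$ and $\dist(\phi,\cN)$ have Lipschitz constants bounded in terms of $\La$. If $x\in Z(u)$, one of them is at least $\delta/2$ on a ball of fixed radius around $x$. With (\ref{pot}) this gives the lower bound. The centers of the covering are given by a maximal subset of $Z(u)$ whose points are at distance at least $2$ from each other.\hfill$\Box$

\medskip

\noindent{\bf Proof of theorem~\ref{th-main}.}

\noindent{\bf Step 1 : Detecting the bubbles.} By lemma~\ref{lm-virial} and the entropy condition (\ref{entropy}),
\be
\label{virial-k}
\int_{\R^3}\big(|D\phi_k|^2+4\,W(\phi_k)\big)\longrightarrow\beta>0\ .
\ee
By lemma~\ref{lm-decay}, $Z(u_k)$ is therefore non-empty for large $k$. We apply lemma~\ref{lm-quanti} and group the centers which stay at bounded distance along a subsequence. This gives $N\ge1$, $R_0>0$ and points $x_k^1,\dots,x_k^N\in Z(u_k)$, with mutual distances tending to infinity, such that $Z(u_k)\subset\bigcup_iB_{R_0}(x_k^i)$. Lemma~\ref{lm-decay} becomes
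\be
\label{decay-k}
|D\phi_k|^2+W(\phi_k)\le C\sum_{i=1}^N\exp(-c\,|x-x_k^i|)\ .
\ee
Translate $x_k^i$ to the origin and pass to the radial gauge. By lemma~\ref{lm-reg}, all the covariant derivatives of $F$ and $\phi$ are uniformly bounded. By (\ref{radial}) and induction, so are all the ordinary derivatives of $A$ and $\phi$ on each compact set. A subsequence converges in $C^\infty_{loc}$ to a pair $u^i$ with $\eta_1\le Y(u^i)\le\beta$. Since $b\to0$, this pair solves (\ref{YMH}).

\medskip

\noindent{\bf Step 2 : No energy is lost.} By (\ref{decay-k}), the integral of $|D\phi_k|^2+4W(\phi_k)$ outside $\bigcup_iB_R(x_k^i)$ tends to $0$ as $R\to\infty$, uniformly in $k$. Hence (\ref{virial-k}) gives
\[
\beta=\sum_{i=1}^N\int_{\R^3}\big(|D\phi^i|^2+4\,W(\phi^i)\big)=\sum_{i=1}^NY(u^i)\ ,
\]
where the last equality is lemma~\ref{lm-virial} with $\sigma=0$.

\medskip

\noindent{\bf Step 3 : The index.} Let $E_i$ be a finite dimensional space of compactly supported variations on which $d^2Y(u^i)$ is negative definite. Transport $E_i$ to $u_k$ by the translation and the gauge of step 1. With $w_k=1+\sigma_k\om$, the ratio $w_k(x_k^i+\cdot)/w_k(x_k^i)$ tends to $1$ locally uniformly. So the form $d^2Y^{\sigma_k}(u_k)/w_k(x_k^i)$ on the transported space converges to $d^2Y(u^i)$ on $E_i$. For large $k$ the transported spaces have disjoint supports, and thus $\sum_i\dim E_i\le\ind(u_k)$.

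\medskip

\noindent{\bf Step 4 : The charges.} We have $|\ov\phi(x)-\phi(x)|\le\sup_{B_1(x)}|D\phi|$. By (\ref{decay-k}), the charges of $u_k$ and $u^i$ can therefore be computed with $\Pi\circ\phi$ in place of $\Pi\circ\ov\phi$. The map $\Pi\circ\phi_k$ is defined outside the balls $B_{R_0}(x_k^i)$, whose closures are disjoint for large $k$. For large $k$ its class on $\p B_{R_0}(x_k^i)$ is the charge of $u^i$. The complement of these balls is simply connected, so the map lifts to the universal cover of $\cN$, where $\pi_2=H_2$. A large sphere is homologous to the sum of the $N$ small ones. This proves the last assertion.\hfill$\Box$

\section{The proof of theorem~\ref{th-neutral}.}
\label{sec-neutral}

Since $\pi_3(H)=0$, the map $\pi_3(G)\to\pi_3(\cN)$ is injective. Since $G$ is not abelian, $\pi_3(G)\ne0$. If $\pi_2(\cN)=0$, every solution is neutral and corollary~\ref{co-exist} with $k=3$ concludes. So we assume $\pi_2(\cN)\ne0$.

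By corollary~\ref{co-exist} there are {\it charged}, that is non-neutral, solutions. Let $M$ be the infimum of their energies. By lemma~\ref{lm-mean}, $M\ge\eta_0$. We apply theorem~\ref{th-main} with $\sigma_k=0$ to a minimizing sequence. One of the limiting solutions is charged, so $M$ is attained by some solution $u=(A,\phi)$.

We shall construct an essential family of neutral pairs over $S^1$ whose energy stays below $2M$. This suffices. Indeed theorem~\ref{th-minmax} then gives non-trivial solutions of index at most $1$ and of total energy less than $2M$, whose charges add up to zero. If one of them were charged, at least two would be, which is impossible.

\medskip

\noindent{\bf Step 1 : Removing the massive fields at infinity.} By lemmas~\ref{lm-decay} and~\ref{lm-quanti}, $|D\phi|$ and $\dist(\phi,\cN)$ decay exponentially. So does $|D^2\phi|$, by interpolation along straight lines, since $D^3\phi$ is bounded. For large $|x|$ let $\psi:=\Pi\circ\phi$ and $a:=\alpha(\psi,D\psi)$. By equivariance, $|a|+|Da|\le Ce^{-c|x|}$. For large $R$ set
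\[
u'=(A',\phi'):=\Big(A+\chi(|x|/R)\,a\ ,\ \phi+\chi(|x|/R)\,(\psi-\phi)\Big)\ .
\]
The pair $u'$ has the charge of $u$, and $Y(u')\le M+Ce^{-cR}$ for some $c>0$. Outside $B_{2R}$, the field $\phi'$ takes its values in $\cN$ and is parallel for $A'$.

Let $\h$ be the Lie algebra of $H$. For $X\in\h$ and $y=gv\in\cN$ we set $X(y):=\Ad_gX$. This is well defined because $H$ is abelian. Outside $B_{2R}$, the connection $A'$ reduces to the principal $H$-bundle $\{(x,g):gv=\phi'(x)\}$. Its curvature is thus $F'=f(\phi')$, where $f$ is a closed $\h$-valued 2-form. By Chern-Weil theory,
\[
\int_{\p B_r}f=2\pi q\quad\mbox{for }r\ge2R\ ,\qquad\mbox{where }q\in\h\ \mbox{ and }\ \exp(2\pi q)=1\ .
\]
Up to sign, $q$ is the image of the charge under the connecting map $\pi_2(\cN)\to\pi_1(H)$. This map is injective because $\pi_2(G)=0$. So $q\neq0$, and $q$ does not depend on $R$.

The Cauchy-Schwarz inequality on spheres gives $\int_{|x|>10R}e(u')\ge\pi|q|^2/(20R)$. The region $\{|x|>10R\}$ is covered by the six half-spaces $\{\pm x_i>5R\}$. After a rotation, we may assume that $\{x_3>5R\}$ carries at least one sixth of this energy. Then, for $R$ large enough and from now on fixed,
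\be
\label{half}
\int_{x_3<5R}e(u')\le M+Ce^{-cR}-\frac{\pi|q|^2}{120\,R}<M\ .
\ee

\noindent{\bf Step 2 : Folding.} Let $0<\ep<R$. Let $h$ be the convolution of $-|t|$ with an even probability density, smooth and supported in $[-\ep,\ep]$. Then $|h'|\le1$, $h(t)=-|t|$ for $|t|\ge\ep$, and $-\ep\le h\le0$ on $[-\ep,\ep]$. For $\ell\in[4R,5R]$ set
\[
\Theta(x):=\big(x_1,\,x_2,\,\ell+h(x_3-\ell)\big)\ ,\qquad u''=(A'',\phi''):=\Theta^*u'\ .
\]
As $\Theta$ is 1-Lipschitz, $e(u'')\le e(u')\circ\Theta$. With $\mu(s):=\int_{x_3=s}e(u')$ we obtain
\[
Y(u'')\le2\int_{x_3<\ell}e(u')+\int_{-\ep}^{\ep}\mu(\ell+h(t))\,dt\ .
\]
The average of the last term over $\ell\in[4R,5R]$ is at most $2\ep\,Y(u')/R$. By (\ref{half}) we can fix $\ep$ and $\ell$ such that $Y(u'')<2M$.

On $B_{3R}$ we have $u''=u'$. Outside a compact set, $\phi''$ is parallel and takes its values in $\cN$. The image of a large sphere under $\Theta$ avoids both $\ov{B_{2R}}$ and the positive $x_3$-axis, and the complement of these two sets is contractible. Hence $u''$ is neutral.

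\medskip

\noindent{\bf Step 3 : Rotating one half with respect to the other.} Let $\zeta$ be a smooth function on $B_{3R}$, equal to $0$ near $\ov{B_{2R}}$ and to $1$ for $|x|\ge5R/2$. On $B_{3R}$ define
\[
X:=\zeta\ q(\phi')\ ,\qquad g_t:=\exp(tX)\ ,\qquad t\in[0,2\pi]\ .
\]
For $|x|\ge5R/2$ we have $D_{A'}X=0$ and $X\phi'=0$, so $g_t\cdot u''=u''$ there. The pair $u_t$, equal to $g_t\cdot u''$ in $B_{3R}$ and to $u''$ outside, is therefore smooth, and $e(u_t)=e(u'')$. The map $g:=g_{2\pi}$ equals $1$ near the origin and for $|x|\ge5R/2$. We extend it by $1$, so that $u_{2\pi}=g\cdot u''$.

We claim that the class of $g$ in $\pi_3(G)$ is not zero. For a path of connections $A_t$ on $B_{3R}$ which coincide near the boundary, the quantity
\[
I:=\int dt\int_{B_{3R}}\langle\dot A_t\wedge F_{A_t}\rangle
\]
is a difference of Chern-Simons functionals, and depends only on the end points. If $A_t=k_t\cdot A''$ for a path of gauge transformations $k_t$, then $\dot A_t=-D_{A_t}(\dot k_tk_t^{-1})$. The Bianchi identity and Stokes' formula give
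\[
I=-\int dt\int_{\p B_{3R}}\langle\dot k_tk_t^{-1},F_{A_t}\rangle\ .
\]
For $k_t=g_t$ this equals $-4\pi^2|q|^2\ne0$. If the class of $g$ were zero, we could join $1$ to $g$ by a smooth path $k_t$ equal to $1$ near the boundary, and we would find $I=0$. This proves the claim.

\medskip

\noindent{\bf Step 4 : The loop is essential.} Let $g^s(x):=g(sx)$, so that $g^1=g$ and $g^0=1$. We follow the path $u_t$ from $u''$ to $g\cdot u''$, and return to $u''$ along $g^s\cdot u''$. This is a family over $S^1$ of neutral pairs, all with the energy density $e(u'')$. On a large sphere $\p B_L$, the mean $\ov\phi$ equals $\phi''$ along the first arc and $g^s\phi''$ along the second.

Suppose that this map extends to $\Psi:S^1\times\ov{B_L}\to\cN$. Let $\Psi_0$ and $\Psi_1$ be the restrictions of $\Psi$ at the parameters $t=0$ and $t=2\pi$. The first arc is a homotopy from $\Psi_0$ to $\Psi_1$ relative to $\p B_L$. The second arc, multiplied by $(g^s)^{-1}$, is a homotopy from $g^{-1}\Psi_1$ to $\Psi_0$ relative to $\p B_L$. So $g^{-1}\Psi_1$ and $\Psi_1$ are homotopic relative to the boundary.

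Since the ball is contractible, $\Psi_1=kv$ for a continuous map $k:\ov{B_L}\to G$. It follows that $(k^{-1}g^{-1}k)\,v$ is homotopic to the constant $v$ relative to the boundary. Deforming $k$ to $1$, we see that the class of $g^{-1}$ is in the kernel of $\pi_3(G)\to\pi_3(\cN)$. This map is injective, which contradicts step 3. The family is thus essential, and theorem~\ref{th-neutral} is proved.\hfill$\Box$

\appendix
\renewcommand{\thesection}{\Alph{section}}
\section{Appendix}

We use the following results of Uhlenbeck \cite{Uh}. They are the case of exponent $2$ and dimension $3$ of theorems B and A$'$ in \cite{We}.

\begin{Th}
\label{th-uhl}{\bf[Uhlenbeck 1982]}
\begin{itemize}
\item[(i)] There is $\ep_0>0$ such that every connection $A\in W^{1,2}(B_1)$ with $\|F_A\|_{L^2}\le\ep_0$ is equivalent, by a $W^{2,2}$ gauge transformation, to a connection satisfying $d^*A=0$ and $\|A\|_{W^{1,2}}\le C\|F_A\|_{L^2}$.
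\item[(ii)] A sequence of connections on $\R^3$ whose curvatures are bounded in $L^2_{loc}$ has a subsequence which converges weakly in $W^{1,2}_{loc}$ after $W^{2,2}_{loc}$ gauge transformations.\hfill$\Box$
\end{itemize}
\end{Th}

\begin{Lm}
\label{lm-reg}
Let $\sigma\in[0,1]$, and let $u\in W^{1,2}_{loc}$ be a weak solution of (\ref{EL}) with $Y(u)\le\La$. Then $u$ is smooth after a $W^{2,2}_{loc}$ gauge transformation, and
\[
\sup_{\R^3}\ \big(|D^jF|+|D^j\phi|\big)\le C_j(\La)\qquad\mbox{for all }j\ge0\ .
\]
\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-reg}.} Choose $r=r(\La)\le1$ with $2r\La\le\ep_0^2$. After rescaling, theorem~\ref{th-uhl} (i) applies on every ball of radius $r$. In the resulting gauge, $A$ and $\phi$ are bounded in $W^{1,2}$ in terms of $\La$, and (\ref{EL}) takes the form
\[
\Delta u=\Phi(x,u,\nabla u)\ ,\qquad|\Phi|\le C\,(1+|u|)\,|\nabla u|+C\,(1+|u|^3)\ .
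\]
Here $\Phi$ is smooth, and its derivatives are bounded on bounded sets of $(u,\nabla u)$, uniformly in $x$ and $\sigma$. The right-hand side is in $L^{3/2}$. Interior elliptic estimates bound $u$ successively in $W^{2,3/2}\subset W^{1,3}$, in $W^{2,2}\subset W^{1,6}\cap L^\infty$, and in $W^{2,6}\subset C^{1,1/2}$. Schauder estimates then bound all derivatives on the ball of radius $r/2$. This gives the stated inequalities.

The transition map between two gauges in which $A$ is smooth solves a linear first order system with smooth coefficients, so it is smooth. These transition maps define a smooth bundle over $\R^3$, which is trivial. A global trivialization provides the required gauge.\hfill$\Box$

\end{document}
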